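\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\fra}{\mathfrak a}
\newcommand{\frb}{\mathfrak b}
\newcommand{\frd}{\mathfrak d}
\newcommand{\fram}{\mathfrak m}
\newcommand{\frp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
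\newcommand{\KH}{\mathrm{KH}}
\newcommand{\Hir}{\mathrm{Hir}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\height}{ht}

\begin{document}

\title{Limits of Frobenius thresholds and bounds on multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rodr\'iguez-Villalobos and Schwede proved that for a parameter ideal $J$, the Frobenius thresholds $c_*^{J_p}(\fra_p)$ of the mod-$p$-reductions converge to the Hironaka threshold. We bound the error by $C/p$ with $C$ independent of $J$, for a class of ideals that also contains those of finite projective dimension. For arbitrary $J$, we show that the limit always exists in dimension two and can fail to exist in every higher dimension. Finally, we bound the thresholds of parameter ideals from below by mixed multiplicities, in both characteristics. This proves the multiplicity conjecture of Huneke-Musta\c{t}\u{a}-Takagi-Watanabe and its characteristic zero analog.
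\end{abstract}
\maketitle

\section{Introduction}

Suppose $R$ is a Noetherian ring of characteristic $p>0$ and $\fra\subseteq\sqrt J$ are proper ideals. With $q$ running over the powers of $p$, consider
\[
 c^J(\fra)=\lim_{q\to\infty}\frac{\max\{N \mid \fra^N\nsubseteq J^{[q]}\}}{q},
 \qquad
 c_*^J(\fra)=\lim_{q\to\infty}\frac{\max\{N\mid \fra^N\nsubseteq (J^{[q]})^*\}}{q}.
\]
The first is the $F$-threshold of \cite{MTW,HMTW}, which exists by \cite{DNP}. The second is its tight closure variant from \cite{MM}, and clearly $c_*^J(\fra)\le c^J(\fra)$.

Recently, Rodr\'iguez-Villalobos and Schwede \cite{RS} found characteristic zero counterparts. Let $R\supseteq\bQ$ be an excellent domain with a dualizing complex, and let $Z\to\Spec R$ be a log resolution with $\fra\cO_Z=\cO_Z(-D)$. Their \emph{Hironaka threshold} is the positive rational number
\[
 c^J_{\Hir}(\fra)=\min\{t\ge0\mid R\to R/J\Lotimes\RG(\cO_Z(\lfloor tD\rfloor))\text{ is zero}\}.
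\]
Putting a Koszul complex in place of $R/J$ gives the \emph{Koszul-Hironaka threshold} $c^J_{\KH}(\fra)\ge c^J_{\Hir}(\fra)$. When $J$ is a parameter ideal the two agree, and \cite[Theorem C]{RS} identifies them with $\lim_{p\to\infty}c_*^{J_p}(\fra_p)$. We ask how fast this limit is reached, what happens for other $J$, and how small the thresholds can be.

Our first result applies when $J$ has a \emph{standard complex} (Definition \ref{def.Standard}). Parameter ideals, their powers, and ideals of finite projective dimension all have one.

\begin{theoremA}[Theorem \ref{thm.Rate}]
Suppose $R$ is geometrically integral and of finite type over a field of characteristic zero, and $\fra\neq0$. There is a constant $C$, depending only on $R$ and $\fra$, such that for every proper ideal $J$ with $\fra\subseteq\sqrt J$ that has a standard complex,
\[
 c^J_{\Hir}(\fra)-\frac Cp\ \le\ c_*^{J_p}(\fra_p)\ \le\ c^J_{\Hir}(\fra)
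\]
on a dense open set of reductions. If $R$ has rational singularities outside $V(\fra)$, the same bounds hold for $c^{J_p}(\fra_p)$.
\end{theoremA}

In \cite{RS} there is no rate, and the statement for $c^{J_p}(\fra_p)$ assumes weakly $F$-regular type. The order $1/p$ is optimal already for the cusp \cite{MTW}. For smooth $R$ the estimate is due to Musta\c{t}\u{a}-Zhang \cite{MZ}, and like them we use the method of Hara \cite{Hara}. The same class of ideals appears in the appendix of \cite{EMRS}, where their tight closure is shown to come from characteristic zero. Thus the main new point in Theorem A is the uniform error term on a singular ring.

Next we remove all hypotheses on $J$.

\begin{theoremB}[Theorems \ref{thm.Surface} and \ref{thm.NoLimit}]
With $R$ as in Theorem A, if $\dim R\le2$, then $\lim_{p\to\infty}c_*^{J_p}(\fra_p)$ exists for all nonzero proper ideals with $\fra\subseteq\sqrt J$. This fails in every dimension at least three. Indeed, if
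\[
 R=\bQ[x,y,z,w]/(x^7+y^7-z^7),\qquad J=(x^4,y^4,z^4,w),\qquad \fra=(x^3y^3+w),
\]
then $c_*^{J_p}(\fra_p)=c^{J_p}(\fra_p)$ equals $1$ for $p\equiv3\pmod 7$ and equals $2$ for $p\equiv2\pmod7$.
\end{theoremB}

For homogeneous ideals in two-dimensional graded rings, limits of this kind were obtained by Trivedi and Watanabe \cite{TrW,Tri}. We need no grading. The example is built from the tight closure computation of Brenner-Katzman \cite{BK}. We do not know whether the limit exists for every $J$ when $R$ has higher dimension and isolated or log terminal singularities.

Finally we turn to lower bounds. Huneke-Musta\c{t}\u{a}-Takagi-Watanabe conjectured that
\[
 e(\fra)\ge\Big(\frac d{c^J(\fra)}\Big)^de(J)
\]
in any $d$-dimensional Noetherian local ring $(R,\fram)$ of characteristic $p$, whenever $\fra$ is $\fram$-primary and $J$ is generated by a system of parameters \cite[Conjecture 5.1]{HMTW}. This is known for homogeneous systems of parameters in graded rings \cite{HTW}, and when $R$ is regular and $J$ is generated by powers of regular parameters \cite[Theorem 5.6]{HMTW}. The latter case is carried over to characteristic zero in \cite[Section 7]{RS}. We prove a stronger inequality in general.

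\begin{theoremC}[Theorem \ref{thm.Multiplicity}]
Suppose $(R,\fram)$ is Noetherian local of dimension $d\ge1$, $J$ is generated by a system of parameters, and $\fra$ is $\fram$-primary. Let $e_j$ be the mixed multiplicity of $j$ copies of $\fra$ and $d-j$ copies of $J$. If $R$ has characteristic $p>0$, then
\[
 c_*^J(\fra)\ \ge\ \frac{e_0}{e_1}+\frac{e_1}{e_2}+\dots+\frac{e_{d-1}}{e_d}\ \ge\ d\Big(\frac{e(J)}{e(\fra)}\Big)^{1/d}.
\]
If $R\supseteq\bQ$ is an excellent domain with a dualizing complex, the same holds for $c^J_{\KH}(\fra)$.
\end{theoremC}

For $R$ regular and $J=\fram$, the outer inequality is due to de Fernex-Ein-Musta\c{t}\u{a} \cite{dFEM} and Takagi-Watanabe \cite{TaW}, and the finer one to Demailly-Pham \cite{DP} and, in characteristic $p$, Baily \cite{Bai}. Theorem C also makes \cite[Theorem A]{RS} quantitative for full systems of parameters: if $\fra\supseteq J$ has threshold $d$, then $e(\fra)\ge e(J)$, and so $\overline\fra=\overline J$ by Rees' theorem.

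The proof in \cite{dFEM} degenerates $\fra$ to a monomial ideal and takes a supporting hyperplane of the Newton polyhedron. We keep the hyperplane. In place of the degeneration we use flag valuations, as in the theory of Okounkov bodies \cite{LM}, one for each branch of a curve cut out by general elements of $J$. The key is that sorting elements by the branch on which their value is smallest yields one convex set for each branch.

\section{Preliminaries}

We write $\Gamma(\mathcal F)$ and $\RG(\mathcal F)$ for global sections and derived global sections. Throughout, $q=p^e$.

\subsection{Frobenius thresholds}
If $g\notin I^*$, then $g^p\notin(I^{[p]})^*$. Hence the sequence defining $c_*^J(\fra)$ is nondecreasing, and $\fra^N\subseteq(J^{[q]})^*$ whenever $N>q\,c_*^J(\fra)$. All four thresholds above depend only on $\overline\fra$, and they are divided by $l$ when $\fra$ is replaced by $\fra^l$. In characteristic $p$ this is immediate from the definitions; for characteristic zero see \cite[Section 4]{RS}.

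Suppose $R$ is a domain of finite type over a field of characteristic $p$. If $\delta\ne0$ and $R_\delta$ is regular, then some power of $\delta$ is a test element \cite[Theorem 6.1]{HH94}.

\begin{lemma}\label{lem.Basic}
With $R$ as above, the following hold.
\begin{enumerate}
\item $c_*^J(\fra)=c_*^{JS}(\fra S)$ for every finite extension of domains $R\subseteq S$.
\item Neither $c^J(\fra)$ nor $c_*^J(\fra)$ changes if we invert an element of $1+J$.
\item If $R$ is regular outside $V(\fra)$, then $c^J(\fra)=c_*^J(\fra)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), recall that $(IS)^*\cap R=I^*$. For (2), the rings $R/J^{[q]}$ do not change. For (3), a fixed power of $\fra$ multiplies every $(J^{[q]})^*$ into $J^{[q]}$.
\end{proof}

\subsection{Reduction modulo $p$}

\begin{setting}\label{set.Model}
Let $R$ be geometrically integral of dimension $d$ and of finite type over a field $k$ of characteristic zero, and let $\fra\subseteq\sqrt J$ be nonzero proper ideals. Fix a model of these data over a finitely generated $\bZ$-algebra $A\subseteq k$. For a closed point $s\in\Spec A$, we denote the fibers by $R_s,\fra_s,J_s$ and the characteristic of $k(s)$ by $p$. A statement holds for \emph{general $s$} if it holds at all closed points of a dense open subset of $\Spec A$.
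\end{setting}

Enlarging $A$ replaces a general $R_s$ by a finite extension of its ground field, which changes neither threshold. Extending $k$ does not change $c^J_{\Hir}(\fra)$, by flat base change. So in proofs we take $k$ algebraically closed, and we enlarge and localize $A$ freely. In particular, $A$ is smooth over $\bZ$, $p\gg0$, and any finite amount of geometric data spreads out flatly. When working on a fiber we usually drop the subscript $s$.

\subsection{Closure operations}\label{subsec.Closure}
For an ideal $I$ of a complete local domain $R$ containing a field, let $I^{\cl}$ be the tight closure in characteristic $p$, and the Koszul-Hironaka closure of \cite{EMRS} in characteristic zero. We will use three properties.
\begin{enumerate}
\item[(C1)] The operation preserves containments, and $I^{\cl}\subseteq\overline I$.
\item[(C2)] $I^{\cl}S\subseteq(IS)^{\cl}$ for every finite map $R\to S$ of such domains, injective or not.
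\item[(C3)] If $y_1,\dots,y_d$ is a system of parameters and $0\le a<b$, then
\[
 (y_1,\dots,y_{d-1},y_d^b)^{\cl}:y_d^a\subseteq(y_1,\dots,y_{d-1},y_d^{b-a})^{\cl}.
\]
\end{enumerate}
For tight closure see \cite[Theorems 5.2 and 7.15]{HH90} and \cite[Theorem 6.24]{HH94}. For Koszul-Hironaka closure see \cite[Section 3, Theorem 4.1 and Remark 6.6]{EMRS}. In characteristic zero we also need the following consequence of \cite[Proposition 5.2]{RS}: if $t\ge c^J_{\KH}(\fra)$ is rational and $f\in\fra^N$, then $f^{t/N}\in(JS)^{\cl}$ for any finite extension domain $S$ containing $f^{t/N}$.

\section{The rate of convergence}

In this section we prove Theorem A. We start with the upper bound, which holds for every $J$. For $c^J_{\KH}(\fra)$ in place of $c^J_{\Hir}(\fra)$, compare with \cite[Proposition 8.1]{RS}.

\begin{proposition}\label{prop.Upper}
In Setting \ref{set.Model}, we have $c_*^{J_s}(\fra_s)\le c^J_{\Hir}(\fra)$ for general $s$. If $R$ has rational singularities outside $V(\fra)$, then also $c^{J_s}(\fra_s)\le c^J_{\Hir}(\fra)$.
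\end{proposition}
\begin{proof}
Set $c=c^J_{\Hir}(\fra)$, and let $\frd$ be the image of $\Hom_{D(R)}(\RG(\cO_Z),R)\to R$, $\psi\mapsto\psi(1)$. Its formation commutes with flat base change. Hence $\frd\ne0$, and under the extra hypothesis $\frd$ contains a power of $\fra$. Choose finitely many $\psi$ whose values $\delta=\psi(1)$ generate $\frd$. These maps spread out over $A$, as does the vanishing of $R\to R/J\Lotimes\RG(\cO_Z(\lfloor cD\rfloor))$. Both then pass to the fibers by derived base change.

Work on a general fiber and take $g\in\fra^{\lceil cq\rceil}$. The rule $h\mapsto gh^q$ defines a map $\cO_Z(\lfloor cD\rfloor)\to F^e_*\cO_Z$, and the composition
\[
 R\to\RG(\cO_Z(\lfloor cD\rfloor))\to F^e_*\RG(\cO_Z)\xrightarrow{F^e_*\psi}F^e_*R
\]
sends $1$ to $F^e_*(\delta g)$. Applying $H_0(R/J\Lotimes-)$ shows that $\delta g\in J^{[q]}$. Thus $\frd\,\fra^{\lceil cq\rceil}\subseteq J^{[q]}$ for all $q$, which gives the second claim. Applying this containment to all Frobenius powers of $g$ gives $g\in(J^{[q]})^*$, and hence the first claim.
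\end{proof}

\subsection{Standard complexes}

\begin{definition}\label{def.Standard}
A \emph{standard complex for $J$} is a finite complex $P_\bullet=[\,\cdots\to P_1\to P_0=R\,]$ of finitely generated projective modules with $H_0(P_\bullet)=R/J$, such that
\[
 H_i(P_\bullet\otimes\kappa(\frp))=0\quad\text{for all primes $\frp$ and all $i>\height\frp$.}
\]
\end{definition}

This restates the standard conditions on rank and height. A finite projective resolution of $R/J$ is standard by the Auslander-Buchsbaum formula. If $J$ is a parameter ideal on $n$ generators, then its Koszul complex and the Eagon-Northcott complexes of its powers are standard, since they have length $n$ and are exact off $V(J)$. The condition says that the closed set where $H_i(P_\bullet\otimes\kappa(\frp))\ne0$ has codimension at least $i$. It is therefore preserved by extension of the ground field and by general reduction modulo $p$.

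Suppose $R$ is a domain of finite type over a field and $P_\bullet$ is a standard complex for $J$. Shift the dualizing complex $\omega^\bullet$ so that $\omega_R$ sits in degree zero. For a finitely generated module $N$, set $N^\dagger=\mathbf R\Hom(N,\omega^\bullet)$. An element $\phi\in\Hom(N,\omega_R)=H^0(N^\dagger)$ has an image
\[
 [\phi]\in H_0(P_\bullet\otimes N^\dagger)
\]
under the map induced by $R\to P_\bullet$.

\begin{lemma}\label{lem.Acyclic}
Suppose $\psi\in J\Hom(N,\omega_R)$, and $\iota:W\to\omega_R$ is the inclusion of a submodule of $\psi(N)$. Then $[\iota]=0$.
\end{lemma}
\begin{proof}
Let $K=\ker\psi$. Represent $\omega^\bullet$ by the complex of injective hulls with $\omega^j=\bigoplus_{\height\frp=j}E(R/\frp)$. Then $\Hom(K,\omega^j)$ is a direct sum of $R_\frp$-modules with $\height\frp=j$. Over such an $R_\frp$, the complex $P_\bullet$ is homotopy equivalent to a free complex of length at most $j$. Hence $H_i(P_\bullet\otimes\Hom(K,\omega^j))=0$ for $i>j$, and so $H_1(P_\bullet\otimes K^\dagger)=0$. It follows that
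\[
 H_0(P_\bullet\otimes\psi(N)^\dagger)\to H_0(P_\bullet\otimes N^\dagger)
\]
is injective. This map sends the class of the inclusion $\psi(N)\subseteq\omega_R$ to $[\psi]$. But $[\psi]=0$, because $J$ kills $R\to P_\bullet$ up to homotopy. So the class of $\psi(N)\subseteq\omega_R$ vanishes, and restricting it to $W$ gives $[\iota]=0$.
\end{proof}

\subsection{The lower bound}

For a reduced simple normal crossing divisor $E$ on a smooth $d$-dimensional variety $Z$, write $\Omega^j_{Z,E}=\Omega_Z^j(\log E)(-E)$, so that $\Omega^d_{Z,E}=\omega_Z$. We recall two results of Hara.

\begin{lemma}[{\cite[Section 3]{Hara}}]\label{lem.Hara}
Suppose $Z$ is smooth over a perfect field $\kappa$ of characteristic $p$, and $G,G'$ are divisors supported on $E$.
\begin{enumerate}
\item Suppose that $pG\le G'\le pG+(p-1)E$, and that for all $i\ge1$
\[
 H^i(Z,\Omega^{d-i}_{Z,E}(-G'))=0=H^{i+1}(Z,\Omega^{d-i}_{Z,E}(-G)).
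\]
Then $\Tr:F_*\Gamma(\omega_Z(-G'))\to\Gamma(\omega_Z(-G))$ is surjective.
\item Suppose that $Z$ is projective over an affine variety, $p>d$, and $(Z,E)$ lifts to $W_2(\kappa)$. If $G=\lfloor\Delta\rfloor$ for a $\bQ$-divisor $\Delta$ supported on $E$ with $-\Delta$ ample, then $H^i(Z,\Omega^j_{Z,E}(-G))=0$ for $i+j>d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) is \cite[Corollary 3.8]{Hara}. For (1), we have $-E-G'=p(-E-G)+B$ with $0\le B\le(p-1)E$. By \cite[Lemma 3.3]{Hara} and the Cartier isomorphism, the complex $F_*(\Omega^\bullet_{Z,E}(-G'))$ has cohomology sheaves $\Omega^j_{Z,E}(-G)$. Let $\mathcal B^j$ be its sheaves of boundaries. The hypotheses show that $H^{i+1}(\mathcal B^{d-i})=0$ implies $H^i(\mathcal B^{d-i+1})=0$ for $i\ge1$. As $\mathcal B^0=0$, we obtain $H^1(\mathcal B^d)=0$, which gives the surjectivity.
\end{proof}

\begin{theorem}\label{thm.Rate}
In Setting \ref{set.Model}, there is a constant $C$ depending only on $R$ and $\fra$ with the following property. If $J$ has a standard complex, then for general $s$
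\[
 c^J_{\Hir}(\fra)-C/p\le c_*^{J_s}(\fra_s)\le c^J_{\Hir}(\fra).
\]
If $R$ has rational singularities outside $V(\fra)$, then the same holds for $c^{J_s}(\fra_s)$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop.Upper}, only the lower bound for $c_*^{J_s}(\fra_s)$ remains.

We first choose $C$. Let $\fra$ have $r$ generators, and fix $\delta\ne0$ with $R_\delta$ smooth. Take a log resolution $Z$ of $\delta\fra$ built from blowups with centers over $V(\delta\fra)$, and write $\fra\cO_Z=\cO_Z(-D)$. There is then a divisor $H\ge\Div_Z(\delta)$ such that $-H$ is ample and $E=(D+H)_{\mathrm{red}}$ has simple normal crossings. For a vector bundle $\mathcal F$, the generators of $\fra$ give an exact Koszul complex
\begin{equation}\label{eq.Koszul}
 0\to\mathcal F(-(l-r)D)\to\dots\to\mathcal F(-(l-1)D)^{\oplus r}\to\mathcal F(-lD)\to0.
\end{equation}
After replacing $H$ by a multiple, we have on a model of $Z$ that
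\begin{equation}\label{eq.Serre}
 H^i(\Omega^j_{Z,E}(-lD-nH))=0\qquad\text{for all $i,n\ge1$ and $j,l\ge0$.}
\end{equation}
Indeed, Serre vanishing handles $l<r$, and \eqref{eq.Koszul} gives the rest by induction. The sheaves are flat over $A$ and all of their higher cohomology vanishes, so \eqref{eq.Serre} survives every base change of $A$. Let $h$ be the largest coefficient of $H$, and set $C=h+2$.

Now let $P_\bullet$ be a standard complex for $J$. Set $c=c^J_{\Hir}(\fra)$ and
\[
 G=\lfloor(c-\epsilon)D\rfloor=\lfloor(c-\epsilon)D+\eta H\rfloor,\qquad 0<\eta\ll\epsilon\ll1\text{ rational}.
\]
Since $P_\bullet$ maps to $R/J$, the image of $1$ in $H_0(P_\bullet\otimes\RG(\cO_Z(G)))$ is nonzero. This remains true on a general fiber. To see that, localize $A$ until the homology modules of the model of this complex, the submodule generated by $1$, and the quotient of $H_0$ by that submodule are all $A$-free.

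From now on we work on a general fiber. Lemma \ref{lem.Hara}(2) applies to $G$. In particular, $\omega_Z(-G)$ has no higher cohomology. Let $\iota$ be the inclusion of $W=\Gamma(\omega_Z(-G))$ into $\omega_R$. Grothendieck duality identifies $\RG(\cO_Z(G))$ with $W^\dagger$ and $1$ with $\iota$, and so $[\iota]\ne0$.

Set $m=\lfloor cp\rfloor-h-1$ and $G_1=mD+H$. We claim that $pG\le G_1\le pG+(p-1)E$ for $p\gg0$. Consider a component of $E$ with coefficients $a,b,g$ in $D,H,G$. If $a=0$, then $g=0$ and $0\le b\le p-1$. If $a\ge1$, then $g<ca\le g+1$, so
\[
 pg\le(cp-h-2)a\le ma+b\le cpa-1\le pg+p-1.
\]
This proves the claim. Apply Lemma \ref{lem.Hara}(1) to $(G,G_1)$, and then to $(G_1,pG_1)$, $(pG_1,p^2G_1)$, and so on. The required vanishings are \eqref{eq.Serre} and Lemma \ref{lem.Hara}(2). With $n=p^{e-1}$ we obtain
\[
 W=\Tr^e\big(F^e_*\Gamma(\omega_Z(-nmD-nH))\big).
\]
By \eqref{eq.Serre}, the complex \eqref{eq.Koszul} for $\mathcal F=\omega_Z(-nH)$ and $l\ge r$ is exact on global sections. Hence for $e\gg0$
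\[
 \Gamma(\omega_Z(-nmD-nH))\subseteq\fra^{nm-r}\,\Gamma(\omega_Z(-nH))\subseteq\delta^n\fra^{nm-r}\omega_R.
\]

Take $e$ so large that $\delta^n$ is a test element, and suppose that $\fra^{nm-r}\subseteq(J^{[q]})^*$. Then generators $g_1,\dots,g_u$ of $\delta^n\fra^{nm-r}$ lie in $J^{[q]}$. So the map
\[
 \psi:N=(F^e_*\omega_R)^{\oplus u}\to\omega_R,\qquad(\theta_i)\mapsto\Tr^e\Big(\sum g_i\theta_i\Big),
\]
belongs to $J\Hom(N,\omega_R)$, and its image contains $W$. Lemma \ref{lem.Acyclic} gives $[\iota]=0$, a contradiction. Therefore $c_*^{J_s}(\fra_s)\ge(nm-r)/(np)$ for all large $e$, and in the limit $c_*^{J_s}(\fra_s)\ge m/p\ge c-C/p$.
\end{proof}

\section{Arbitrary ideals}

In this section we prove Theorem B. Note first that without a standard complex, the limit need not be either threshold of \cite{RS}. For $R=k[x,y,z]/(xy-z^2)$ and $\fra=J=(x,y,z)$, the Frobenius thresholds equal $3/2$ \cite[Section 2]{HMTW}. However, $D$ is reduced on the blowup of the origin, so $c^J_{\Hir}(\fra)$ and $c^J_{\KH}(\fra)$ are integers.

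\subsection{Surfaces}
Following Brenner \cite{Bre}, we express ideal membership as the vanishing of a cohomology class of a syzygy bundle. By the \emph{slopes} of a bundle on a smooth projective curve we mean its Harder-Narasimhan slopes. Resolutions are projective, with simple normal crossing exceptional locus. We begin with a well-known vanishing, compare with \cite{Wahl}.

\begin{lemma}\label{lem.Wahl}
Suppose $Y$ is a resolution of a normal affine surface, in any characteristic, with exceptional locus $E$. If a vector bundle $\cW$ has all slopes $\le0$ on every exceptional curve, then $H^1_E(Y,\cW)=0$ and $H^1(Y,\cW^\vee\otimes\omega_Y)=0$.
\end{lemma}
\begin{proof}
We have $H^1_E(Y,\cW)=\varinjlim H^0(\cW(B)|_B)$, where $B$ runs over effective exceptional divisors. By negative definiteness, each $B\ne0$ has a component $C$ with $B\cdot C<0$, and then $H^0(\cW(B)|_C)=0$. The kernel of $\cW(B)|_B\to\cW(B)|_C$ is $\cW(B-C)|_{B-C}$, so $H^0(\cW(B)|_B)=0$ by induction. The second group is dual to the first by formal duality.
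\end{proof}

\begin{lemma}\label{lem.Extension}
Suppose $Z$ is a resolution of a normal affine surface over an algebraically closed field of characteristic zero. Let $\cS$ be a vector bundle on $Z$, let $D\ge0$ be a divisor containing every exceptional curve, and let $\epsilon>0$. Then there are a finite cover $\rho:Y\to Z$ with $Y$ smooth, a bundle $\cE$ on $Y$ that equals $\rho^*\cS$ off the exceptional curves, and an exceptional divisor $0\le T\le\epsilon\rho^*D$, such that $\cE^\vee$ and $\cE(-T)$ are ample on every exceptional curve.
\end{lemma}
Here $Y$ is a resolution of $\Spec\Gamma(\cO_Y)$, and its exceptional curves are the curves lying over those of $Z$.
\begin{proof}
For an exceptional curve $C$, set $b(C)=\sum|C_1\cdot C|$, where $C_1$ runs over all exceptional curves of the same surface. Choose an effective exceptional $H$ on $Z$ with $-H\cdot C>2b(C)$ for all $C$, and choose $N$ with $2H\le N\epsilon D$. Kawamata's covering lemma \cite[Proposition 4.1.12]{Laz} gives $\rho$ such that each $\rho^*C$ is $N$ times a smooth divisor and these divisors have simple normal crossings. Put $H'=\rho^*H/N$. If $C'$ maps onto $C$ with degree $m$, the projection formula gives $H'\cdot C'=\frac mN H\cdot C$. It also gives $b(C')=\frac mNb(C)$, as the curves over $C$ are disjoint. Thus $-H'\cdot C'>2b(C')$.

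The next step is Langer's \cite[Lemma 1.3]{Lan}, and we include the argument. Let $V\subseteq Y$ be the complement of the exceptional curves. Among the bundles on $Y$ extending $\rho^*\cS|_V$, choose $\cE_0$ minimizing the nonnegative integer
\[
 \chi(\cE_0)=\dim_k\Gamma(V,\cE_0)/\Gamma(Y,\cE_0)+\dim_kH^1(Y,\cE_0).
\]
For two extensions $\cE'\subseteq\cE''$, the long exact sequence shows that $\chi(\cE')-\chi(\cE'')$ is the Euler characteristic of $\cE''/\cE'$. Apply this to the elementary transformations of $\cE_0$ along a curve $C'$ of genus $g$. Quotient bundles of $\cE_0|_{C'}$ then have Euler characteristic $\ge0$, and subbundles of $\cE_0(C')|_{C'}$ have Euler characteristic $\le0$. By Riemann-Roch, the slopes of $\cE_0|_{C'}$ lie in $[g-1,\,g-1-C'^2]$.

Let $B$ be the exceptional $\bQ$-divisor with $B\cdot C'=1-g(C')$ for all $C'$. The slopes of $\cE_0(\lfloor B\rfloor)|_{C'}$ lie in $[-b(C'),2b(C')]$. Set $\cE=\cE_0(\lfloor B\rfloor+H')$ and $T=2H'$. Then $\cE^\vee$ and $\cE(-T)$ have positive slopes on each $C'$, and so they are ample there by \cite{Hart}.
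\end{proof}

\begin{proposition}\label{prop.Dichotomy}
In Setting \ref{set.Model}, suppose $d=2$ and write $c_s=c_*^{J_s}(\fra_s)$. Let $t,\epsilon>0$ be rational. Then either $c_s\ge t$ for general $s$, or $c_s\le(1+\epsilon)t$ for general $s$.
\end{proposition}
\begin{proof}
We use Lemma \ref{lem.Basic} to simplify the situation. Write $\fra=(f_1,\dots,f_r)$. Pass to a normal finite extension containing the $f_i^t$, and replace each $f_i$ by $f_i^t$. This divides $c_s$ by $t$, so we may assume that $t=1$ and $R$ is normal. After inverting an element of $1+J$, the finitely many singular points lie in $V(J)\subseteq V(\fra)$. In particular $c_s=c^{J_s}(\fra_s)$.

Take a resolution $Z$ that is an isomorphism outside $V(\fra)$, with $\fra\cO_Z=\cO_Z(-D)$ and $J\cO_Z=\cO_Z(-G)$. If $D\not\ge G$, then $\fra_s^q\nsubseteq J_s^{[q]}$ for all $q$, and so $c_s\ge1$. Assume then that $D\ge G$. Generators of $J$ give an exact sequence of vector bundles
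\[
 0\to\cS\to\cO_Z^{\oplus n}\to\cO_Z(-G)\to0.
\]
Apply Lemma \ref{lem.Extension}, pull everything back to $Y$, and replace $R$ by $\Gamma(\cO_Y)$. This ring is still normal, and regular outside $V(\fra)$. Let $E$ be the exceptional locus and $V=Y\setminus E$, so that $\Gamma(V,\cO_Y)=R$. Let $\xi\in H^1(V,\cE(D))=H^1(V,\cS(D))$ be the coboundary of $1\in\Gamma(V,\cO_Y(D-G))$. On a general fiber, and for $g\in\fra^q$, the class $g\cdot F^{e*}\xi$ is the coboundary of $g\in\Gamma(V,\cO_Y(-qG))$. Hence
\begin{equation}\label{eq.Membership}
 g\in J^{[q]}\iff g\cdot F^{e*}\xi=0\text{ in }H^1(V,F^{e*}\cE).
\end{equation}

Ampleness of a $\bQ$-twisted bundle is an open condition. So there is an $\eta>0$ such that, for general $s$ and all $e\ge0$, the slopes of $F^{e*}\cE$ and of $F^{e*}(\cE(-T)^\vee)$ on exceptional curves are at most $-\eta q$. Fix a bundle $\mathcal G$ on $Y$, and filter its restriction to each exceptional curve $C$ by line bundles. Since $D\cdot C\le0$ and $p\gg0$, Lemma \ref{lem.Wahl} gives, for general $s$,
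\begin{equation}\label{eq.SurfaceVanishing}
 H^1_E(Y,F^{e*}\cE\otimes\mathcal G(lD))=0\quad\text{and}\quad H^1(Y,F^{e*}(\cE(-T)))=0\qquad(e\ge1,\ l\ge0).
\end{equation}

\emph{Case 1: $\xi$ lifts to $H^1(Y,\cE(D))$.} The lift spreads out to a general fiber. There, any $g\in\fra^{q+\lceil\epsilon q\rceil}$ has $\Div_Y(g)\ge qD+qT$, and so it multiplies $F^{e*}(\cE(D))$ into $F^{e*}(\cE(-T))$. Thus $g\cdot F^{e*}\xi$ comes from $H^1(Y,F^{e*}(\cE(-T)))=0$. By \eqref{eq.Membership} we get $c_s\le1+\epsilon$.

\emph{Case 2: $\xi$ does not lift.} We first check that this persists modulo $p$. The class $\xi$ lifts to some $\xi'\in H^1(Y,\cE(D+B))$, where $B$ is effective and exceptional with $B\cdot C<0$ for all $C$. The image of $\xi'$ in the finite-dimensional space $H^1(\cE(D+B)|_B)$ is nonzero, and it stays nonzero on a general fiber. On that fiber $H^1_E(Y,\cE(D+B))=0$ by Lemma \ref{lem.Wahl}, so $\xi'$ is the only lift of $\xi$ to $\cE(D+B)$. Hence $\xi$ does not lift to $\cE(D)$ there. In other words, its image $\zeta\in H^2_E(Y,\cE(D))$ is nonzero.

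By the Cartier isomorphism, $F_*\cO_Y/\cO_Y$ is a subbundle of $F_*\Omega^1_Y$. So for any bundle $\cW$, the kernel of $H^2_E(\cW)\to H^2_E(F^*\cW)$ is a subquotient of $H^1_E(F^*\cW\otimes\Omega^1_Y)$. Using \eqref{eq.SurfaceVanishing} with $\mathcal G=\Omega^1_Y$, we see by induction that $F^{e*}\zeta\ne0$ in $H^2_E((F^{e*}\cE)(qD))$ for all $e$.

Next let $\mathcal G$ be the cokernel of the subbundle $(f_1,\dots,f_r):\cO_Y(D)\to\cO_Y^{\oplus r}$. By \eqref{eq.SurfaceVanishing}, the map
\[
 (f_1,\dots,f_r):H^2_E\big((F^{e*}\cE)(lD)\big)\to H^2_E\big((F^{e*}\cE)((l-1)D)\big)^{\oplus r}
\]
is injective for $e,l\ge1$. Applying this $q$ times, we find a product $g$ of $q$ of the $f_i$ with $g\cdot F^{e*}\zeta\ne0$. Then $g\notin J^{[q]}$ by \eqref{eq.Membership}. Hence $c_s\ge1$.
\end{proof}

\begin{theorem}\label{thm.Surface}
In Setting \ref{set.Model}, suppose $d\le2$. There is a real number $\ell$ such that for each $\epsilon>0$ we have $|c_*^{J_s}(\fra_s)-\ell|<\epsilon$ for general $s$. If $R$ is normal, the same holds for $c^{J_s}(\fra_s)$.
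\end{theorem}
\begin{proof}
If $d=1$, normalize and apply Theorem \ref{thm.Rate}. Suppose $d=2$, and let $\ell$ be the supremum of those $t\ge0$ with $c_s\ge t$ for general $s$. It is finite, because $c_s\le ln$ when $\fra^l\subseteq J$ and $J$ has $n$ generators. For every rational $t>\ell$, the second alternative of Proposition \ref{prop.Dichotomy} must hold. This proves the first claim. A normal $R$ has isolated singularities, so the last claim follows from Lemma \ref{lem.Basic}(2) and (3).
\end{proof}

\subsection{Higher dimensions}
Adjoining one variable turns tight closure membership into a jump of the threshold. Recall that $u$ lies in the Frobenius closure $I^F$ if $u^q\in I^{[q]}$ for some $q$.

\begin{lemma}\label{lem.Jump}
Suppose $B$ is a domain of finite type over $\mathbb F_p$, $I\subsetneq B$ is an ideal, and $u^2\in I$. In $B[w]$, set $J=(I,w)$ and $f=u+w$. Then
\[
 c_*^J(f)=\begin{cases}1&u\in I^*\\2&u\notin I^*\end{cases}
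 \qquad\text{and}\qquad
 c^J(f)=\begin{cases}1&u\in I^F\\2&u\notin I^F.\end{cases}
\]
\end{lemma}
\begin{proof}
The ring $B[w]$ has a test element that lies in $B$. Comparing coefficients, we see that if $\sum h_jw^j\in(J^{[q]})^*$ with $h_j\in B$, then $h_j\in(I^{[q]})^*$ for all $j<q$. The coefficient of $w^{q-1}$ in $f^{q-1}$ is $1$, so both thresholds are at least $1$. Both are at most $2$, since $f^2\in J$. If $u\in I^*$, then $f^q\in(J^{[q]})^*$ for all $q$, and so $c_*^J(f)=1$. On the other hand, the coefficient of $w^{q-1}$ in
\[
 f^{2q-1}=(u^q+w^q)(u+w)^{q-1}
\]
is $u^q$. So if $u\notin I^*$, then $f^{2q-1}\notin(J^{[q]})^*$ for all $q$, and $c_*^J(f)=2$. The same argument without closures, for $q\gg0$, computes $c^J(f)$.
\end{proof}

\begin{theorem}\label{thm.NoLimit}
For the three-dimensional example of Theorem B, both $c_*^{J_p}(\fra_p)$ and $c^{J_p}(\fra_p)$ equal $1$ if $p\equiv3\pmod7$, and both equal $2$ if $p\equiv2\pmod7$. In particular, neither has a limit.
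\end{theorem}
\begin{proof}
Take $B=\mathbb F_p[x,y,z]/(x^7+y^7-z^7)$, $I=(x^4,y^4,z^4)$ and $u=x^3y^3$. Brenner and Katzman proved that $u\in I^F$ for $p\equiv3\pmod 7$, and that $u\notin I^*$ for $p\equiv2\pmod7$ \cite[Propositions 3.1 and 2.4]{BK}. Now apply Lemma \ref{lem.Jump}.
\end{proof}

Adjoining further variables to $R$ does not change the thresholds, so there are examples in all dimensions at least three. One can also make $\fra$ of finite colength. As $J^{4q}\subseteq J^{[q]}$, the thresholds of $\fra+J^5$ are at most $9/5$ for $p\equiv3$ and at least $2$ for $p\equiv2\pmod 7$.

\begin{example}
In Theorem A, rational singularities cannot be weakened to log canonical ones, even for parameter ideals. Take $B=\mathbb F_p[x,y,z]/(x^3+y^3+z^3)$, $I=(x,y)$ and $u=z^2$. If $p\equiv1\pmod3$, then $B$ is $F$-pure, and so $u\notin I^F$. If $p\equiv2\pmod3$, then $u^p=\pm z(x^3+y^3)^{(2p-1)/3}\in I^{[p]}$. Thus $c^{(x,y,w)}(z^2+w)$ is $2$ in the first case and $1$ in the second.
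\end{example}

\section{Parameter ideals and multiplicity}

In this section we prove Theorem C. Both characteristics are treated at once, using the closure operations of Subsection \ref{subsec.Closure}.

\subsection{Valuations along a curve}
Suppose $R$ is a complete normal local domain of dimension $d\ge1$ with an algebraically closed coefficient field $k$. Let $x_1,\dots,x_d$ be a system of parameters generating $J$, and let $P_1,\dots,P_r$ be the minimal primes of $(x_2,\dots,x_d)$. We call the parameters \emph{transversal} if $x_2,\dots,x_d$ is a regular system of parameters of every $R_{P_i}$.

In that case we define valuations $v_i:R\setminus\{0\}\to\bQ^d$ as follows. Given $f$, let $\alpha_d$ be the largest exponent of $x_d$ dividing $f$ in $R_{P_i}$. Divide by $x_d^{\alpha_d}$, reduce modulo $x_d$, and repeat with $x_{d-1},\dots,x_2$. What remains is a nonzero element of the fraction field of $R/P_i$. Let $\alpha_1$ be its valuation, normalized so that $x_1$ has value $1$, and put $v_i(f)=(\alpha_1,\dots,\alpha_d)$. We order $\bQ^d$ lexicographically, comparing the \emph{last} coordinates first. For $1\le j\le d$, the entries $\alpha_{j+1},\dots,\alpha_d$ are nonnegative, and they all vanish exactly when $f\notin(x_{j+1},\dots,x_d)R_{P_i}$.

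Set $w(f)=\min_iv_i(f)$, and let $i(f)$ be the least index attaining this minimum. Thus
\[
 \nu(f):=(w(f),i(f))=\min_i\,(v_i(f),i),
\]
where pairs are compared by their first entries and then by their second. The valuation axioms give the following.
\begin{enumerate}
\item[(V1)] If $\nu(f)<\nu(g)$, then $f+g\neq0$ and $\nu(f+g)=\nu(f)$.
\item[(V2)] If $i(f)=i(g)=i$, then $\nu(fg)=(w(f)+w(g),i)$.
\item[(V3)] $\nu(x_1^{u_1}\cdots x_d^{u_d}f)=(w(f)+u,\,i(f))$ for $u\in\bZ^d_{\ge0}$.
\end{enumerate}

\begin{lemma}\label{lem.Box}
Suppose the parameters are transversal, $0\ne f\in R$, and $w(f)=(\alpha_1,\dots,\alpha_d)$. Let $\tau>0$ be rational. If $f^\tau\in(JS)^{\cl}$ for some finite extension domain $S$, then $\tau\alpha_j\ge1$ for some $j$.
\end{lemma}
\begin{proof}
We induct on $d$. If $d=1$, then $R$ is a discrete valuation ring and the claim follows from (C1). Suppose $d\ge2$. We may assume that $\tau\alpha_d=a/b$ with integers $0\le a<b$.

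Each minimal prime of $x_d$ lies in some $P_l$, and it is generated by $x_d$ in $R_{P_l}$. Since $x_d^{\alpha_d}$ divides $f$ in every $R_{P_l}$ and $R$ is normal, we have $f=x_d^{\alpha_d}g$ with $g\in R$. By (C2) we may enlarge $S$ so that it contains $y=x_d^{1/b}$ and $g^\tau$, with $f^\tau=y^ag^\tau$. Then (C3) and (C1) give
\[
 g^\tau\in\big((x_1,\dots,x_{d-1},y)S\big)^{\cl}.
\]
Let $i=i(f)$ and $Q=x_dR_{P_i}\cap R$, so that $g\notin Q$. Choose a prime $Q'$ of $S$ over $Q$; it contains $y$. Let $R'\subseteq S'$ be the normalizations of $R/Q\subseteq S/Q'$. By (C2), the image $\bar g\in R'$ satisfies $\bar g^\tau\in((x_1,\dots,x_{d-1})S')^{\cl}$.

For each $P_l\supseteq Q$, the ring $(R/Q)_{P_l}=R_{P_l}/(x_d)$ is regular, so normalization does not change it. Hence $x_1,\dots,x_{d-1}$ are transversal in $R'$, and the minimal primes of $(x_2,\dots,x_{d-1})R'$ correspond to the $P_l$ containing $Q$. The associated valuations $v'_l$ satisfy $v_l(f)=(v'_l(\bar g),\alpha_d)$. As $P_i$ is one of these primes, $w(\bar g)=(\alpha_1,\dots,\alpha_{d-1})$. The inductive hypothesis finishes the proof.
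\end{proof}

\subsection{Mixed multiplicities}
We keep the notation $e_j$ of Theorem C, so that $e_0=e(J)$ and $e_d=e(\fra)$. We use two facts from \cite[Sections 17.4 and 17.7]{HS}. First, $e_j^2\le e_{j-1}e_{j+1}$. Second, if the residue field is infinite and $x_d,x_{d-1},\dots$ are successive general elements of $J$, then
\[
 e_j=e\big(\fra;R/(x_{j+1},\dots,x_d)\big)\qquad(1\le j\le d).
\]

\begin{proposition}\label{prop.Weights}
Suppose $(R,\fram)$ is a complete normal local domain with an algebraically closed coefficient field $k$. Let $J=(x_1,\dots,x_d)$ be generated by a system of parameters, let $\fra$ be $\fram$-primary, and let $t>0$ be rational. Assume that
\begin{itemize}
\item[$(\ast_t)$] for all $N\ge1$ and $0\ne f\in\fra^N$, we have $f^{t/N}\in(JS)^{\cl}$ for some finite extension domain $S$.
\end{itemize}
Then there are real numbers $\lambda_1,\dots,\lambda_d>0$ with
\begin{equation}\label{eq.Weights}
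 \lambda_1+\dots+\lambda_d=t\qquad\text{and}\qquad e_j\ge\frac{e_0}{\lambda_1\cdots\lambda_j}\quad(1\le j\le d).
\end{equation}
\end{proposition}
\begin{proof}
The ring $R$ is finite of rank $e_0$ over $R_0=k[[x_1,\dots,x_d]]$. We first reduce to the case that this extension is generically separable. In characteristic $p$, let $R_1$ be the normalization of $R_0$ in the maximal separable subextension of fraction fields, and choose $q$ with $R^q\subseteq R_1$. Let $\frb\subseteq R_1$ be generated by the $q$th powers of generators of $\fra$. Then $(R_1,\frb)$ satisfies $(\ast_{t/q})$. As $\frb R$ is a reduction of $\fra^q$, the mixed multiplicities of $\frb$ and $(x_1,\dots,x_d)R_1$ are $q^je_j/[R:R_1]$. So if $\lambda$ works for $R_1$, then $q\lambda$ works for $R$.

We may therefore choose $0\ne\delta\in R_0$ such that $R_\delta$ is \'etale over $(R_0)_\delta$. Make a $k$-linear change of the parameters, choosing $x_d,\dots,x_2$ successively general. Then the above formula for the $e_j$ holds, and $\delta\notin(x_2,\dots,x_d)R_0$. In particular the parameters are transversal. Write the normalization of $R/P_i$ as $k[[z_i]]$, and let $n_i$ be the order of $x_1$ in it. Computing the rank of $R$ at the prime $(x_2,\dots,x_d)R_0$ gives $\sum n_i=e_0$.

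The ring $R/\bigcap P_i$ has finite colength in $\prod k[[z_i]]$. So there is an $a_0$ such that for all $a\ge a_0$ and all $i$, some $y_{i,a}\in R$ maps to $z_i^a$ in the $i$th factor and to zero in the others. Then
\[
 \nu(y_{i,a})=\big((a/n_i,0,\dots,0),\,i\big).
\]

Now fix $i$ and consider
\[
 \Sigma_i=\{w(f)/N\mid N\ge1,\ 0\ne f\in\fra^N,\ i(f)=i\}\subseteq\bR^d.
\]
It is nonempty, since $x_1^my_{i,a}\in\fra$ for $m\gg0$. By (V2) it is closed under rational convex combinations, so its closure is convex. By $(\ast_t)$ and Lemma \ref{lem.Box}, that closure is disjoint from the open convex set
\[
 \Omega=\{u\in\bR^d\mid u_j<1/t\text{ for all }j\}.
\]
Hence there is a nonzero $\lambda^{(i)}\in\bR^d$ with $\inf_{\Sigma_i}\langle\lambda^{(i)},-\rangle\ge\sup_\Omega\langle\lambda^{(i)},-\rangle$. The supremum is finite, so the entries of $\lambda^{(i)}$ are nonnegative. Scale them to have sum $t$, which makes the supremum equal to $1$. We conclude that
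\begin{equation}\label{eq.Hyperplane}
 \langle\lambda^{(i(f))},w(f)\rangle\ge N\qquad\text{for all }0\ne f\in\fra^N.
\end{equation}

Fix $j$ and $N$, and consider all elements
\[
 y_{i,a}x_2^{u_2}\cdots x_j^{u_j}\qquad\text{with}\qquad\lambda^{(i)}_1\frac a{n_i}+\lambda^{(i)}_2u_2+\dots+\lambda^{(i)}_ju_j<N.
\]
We claim that they are $k$-linearly independent modulo $\fra^N+(x_{j+1},\dots,x_d)$. By (V3) they have distinct values of $\nu$. By (V1), a nontrivial linear combination $g$ has the same value as one of them. In particular the last $d-j$ entries of $w(g)$ vanish. For $0\ne h\in(x_{j+1},\dots,x_d)$ we therefore have $\nu(g)<\nu(h)$, and so $\nu(g+h)=\nu(g)$. By \eqref{eq.Hyperplane}, neither $g$ nor $g+h$ lies in $\fra^N$. This proves the claim.

For $j=d$ the claim shows that there are only finitely many such elements for each $N$, and so every $\lambda^{(i)}_l$ is positive. For any $j$, counting lattice points as $N\to\infty$ now gives
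\[
 e_j=\lim_{N\to\infty}\frac{j!}{N^j}\dim_k\frac R{\fra^N+(x_{j+1},\dots,x_d)}\ \ge\ \sum_{i=1}^r\frac{n_i}{\lambda^{(i)}_1\cdots\lambda^{(i)}_j}.
\]
The function $\lambda\mapsto1/(\lambda_1\cdots\lambda_j)$ is convex on $\bR^d_{>0}$. Hence $\lambda=\sum_i(n_i/e_0)\lambda^{(i)}$ satisfies \eqref{eq.Weights}.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm.Multiplicity}
Suppose $(R,\fram)$ is Noetherian local of dimension $d\ge1$, $J$ is generated by a system of parameters, and $\fra$ is $\fram$-primary. Assume either that $R$ has characteristic $p>0$ and $c=c_*^J(\fra)$, or that $R\supseteq\bQ$ is an excellent domain with a dualizing complex and $c=c^J_{\KH}(\fra)$. Then
\[
 c\ \ge\ \sum_{j=1}^d\frac{e_{j-1}}{e_j}\ \ge\ d\Big(\frac{e(J)}{e(\fra)}\Big)^{1/d}.
\]
If $R$ is formally equidimensional and $d\ge2$, then $e(\fra)=(d/c)^de(J)$ if and only if $\overline{\fra^a}=\overline{J^b}$ for some positive integers $a,b$.
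\end{theorem}
\begin{proof}
Fix a rational $t>c$. Choose a flat local map $R\to R'$ such that $R'$ is complete, its maximal ideal is $\fram R'$, and its residue field is algebraically closed. Let $B$ be the normalization of $R'/\frp$, where $\frp$ is a minimal prime with $\dim R'/\frp=d$. By flatness, $\frp$ contracts to a minimal prime of $R$. We claim that $\fra B$ and $JB$ satisfy $(\ast_t)$.

In characteristic $p$, elements outside the minimal primes of $R$ are nonzero in $B$, so $I^*B\subseteq(IB)^*$ for all ideals $I$. Take $0\ne f\in\fra^NB$, and let $S=B[f^{1/l}]$ where $l$ is a denominator of $t/N$. For $q\gg0$ the integer $m=\lfloor tq/N\rfloor$ satisfies $Nm>cq$. Therefore $(f^{t/N})^q\in f^mS\subseteq(J^{[q]}S)^*$, and so $f^{t/N}\in(JS)^*$.

In characteristic zero, $R\to B$ is injective. So there is a log resolution $Z'$ of $(B,\fra B)$ that maps to $Z$. If $D'$ is the pullback of $D$, we get a map $\RG(\cO_Z(\lfloor tD\rfloor))\to\RG(\cO_{Z'}(\lfloor tD'\rfloor))$ sending $1$ to $1$. Tensoring with the Koszul complex shows that $c^{JB}_{\KH}(\fra B)\le t$. The claim now follows from the last statement of Subsection \ref{subsec.Closure}.

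Proposition \ref{prop.Weights} thus applies to every $B$. By the associativity formula, $e_j$ is the sum over $\frp$ of the length of $R'_\frp$ times the $j$th mixed multiplicity on $B$. Averaging once more and using the same convexity, we find $\lambda$ satisfying \eqref{eq.Weights} for $R$ itself.

Put $\mu_j=e_{j-1}/e_j$ and $\mu_{d+1}=0$, so that $\mu_1\ge\dots\ge\mu_{d+1}$. By \eqref{eq.Weights}, the sums $\sigma_j=\sum_{l\le j}\log(\lambda_l/\mu_l)$ are nonnegative. Using $x-1\ge\log x$ and summing by parts,
\[
 t-\sum_{j=1}^d\mu_j=\sum_{j=1}^d(\lambda_j-\mu_j)\ \ge\ \sum_{j=1}^d\mu_j\log\frac{\lambda_j}{\mu_j}=\sum_{j=1}^d(\mu_j-\mu_{j+1})\sigma_j\ \ge\ 0.
\]
Letting $t\to c$ gives the first inequality. The second is the inequality of arithmetic and geometric means, as $\mu_1\cdots\mu_d=e(J)/e(\fra)$.

Suppose finally that $e(\fra)=(d/c)^de(J)$. Then all $\mu_j$ are equal. Since $e(\fra J)=\sum\binom dje_j$, we get $e(\fra J)^{1/d}=e(\fra)^{1/d}+e(J)^{1/d}$. In a formally equidimensional ring of dimension at least two, this equality forces $\overline{\fra^a}=\overline{J^b}$ for some $a,b>0$, by the theorem of Teissier, Rees-Sharp and Katz \cite{Katz}.

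Conversely, suppose $\overline{\fra^a}=\overline{J^b}$. The threshold of $J$ with respect to itself is at most $d$: use $J^{dq}\subseteq J^{[q]}$ in characteristic $p$, and \cite[Section 6]{RS} in characteristic zero. Hence $c\le da/b=d(e(J)/e(\fra))^{1/d}$, and equality holds.
\end{proof}

\begin{thebibliography}{HMTW08}

\bibitem[Bai26]{Bai} B.~Baily, \emph{Homogeneous ideals with minimal singularity thresholds}, arXiv:2603.08698.

\bibitem[Bre03]{Bre} H.~Brenner, \emph{Tight closure and projective bundles}, J. Algebra \textbf{265} (2003).

\bibitem[BK06]{BK} H.~Brenner and M.~Katzman, \emph{On the arithmetic of tight closure}, J. Amer. Math. Soc. \textbf{19} (2006).

\bibitem[dFEM04]{dFEM} T.~de Fernex, L.~Ein, and M.~Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[DP14]{DP} J.-P.~Demailly and H.~H.~Pham, \emph{A sharp lower bound for the log canonical threshold}, Acta Math. \textbf{212} (2014).

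\bibitem[DNP18]{DNP} A.~De Stefani, L.~N\'u\~nez-Betancourt, and F.~P\'erez, \emph{On the existence of $F$-thresholds and related limits}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[EMRS25]{EMRS} N.~Epstein, P.~M.~McDonald, R.~R.G., and K.~Schwede, \emph{Closure operations induced via resolutions of singularities in characteristic zero}, arXiv:2504.05554.

\bibitem[Har98]{Hara} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Har71]{Hart} R.~Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. \textbf{43} (1971).

\bibitem[HH90]{HH90} M.~Hochster and C.~Huneke, \emph{Tight closure, invariant theory, and the Brian\c{c}on-Skoda theorem}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[HH94]{HH94} M.~Hochster and C.~Huneke, \emph{$F$-regularity, test elements, and smooth base change}, Trans. Amer. Math. Soc. \textbf{346} (1994).

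\bibitem[HMTW08]{HMTW} C.~Huneke, M.~Musta\c{t}\u{a}, S.~Takagi, and K.-i.~Watanabe, \emph{$F$-thresholds, tight closure, integral closure, and multiplicity bounds}, Michigan Math. J. \textbf{57} (2008).

\bibitem[HS06]{HS} C.~Huneke and I.~Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge University Press, 2006.

\bibitem[HTW11]{HTW} C.~Huneke, S.~Takagi, and K.-i.~Watanabe, \emph{Multiplicity bounds in graded rings}, Kyoto J. Math. \textbf{51} (2011).

\bibitem[Kat88]{Katz} D.~Katz, \emph{Note on multiplicity}, Proc. Amer. Math. Soc. \textbf{104} (1988).

\bibitem[Lan26]{Lan} A.~Langer, \emph{Intersection theory and Chern classes on normal varieties II}, arXiv:2611.21118.

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LM09]{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

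\bibitem[MM24]{MM} C.~Meng and A.~Mukhopadhyay, \emph{$h$-function, Hilbert-Kunz density function and Frobenius-Poincar\'e function}, arXiv preprint.

\bibitem[MTW05]{MTW} M.~Musta\c{t}\u{a}, S.~Takagi, and K.-i.~Watanabe, \emph{$F$-thresholds and Bernstein-Sato polynomials}, European Congress of Mathematics, Eur. Math. Soc., 2005.

\bibitem[MZ13]{MZ} M.~Musta\c{t}\u{a} and W.~Zhang, \emph{Estimates for $F$-jumping numbers and bounds for Hartshorne-Speiser-Lyubeznik numbers}, Nagoya Math. J. \textbf{210} (2013).

\bibitem[RS26]{RS} S.~Rodr\'iguez-Villalobos and K.~Schwede, \emph{Thresholds of singularities in characteristic zero}, arXiv:2608.30290.

\bibitem[TW04]{TaW} S.~Takagi and K.-i.~Watanabe, \emph{On $F$-pure thresholds}, J. Algebra \textbf{282} (2004).

\bibitem[Tri]{Tri} V.~Trivedi, \emph{$F$-thresholds $c^I(\mathbf m)$ for projective curves}, J. Pure Appl. Algebra.

\bibitem[TW21]{TrW} V.~Trivedi and K.-i.~Watanabe, \emph{Hilbert-Kunz density functions and $F$-thresholds}, J. Algebra \textbf{567} (2021).

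\bibitem[Wah75]{Wahl} J.~Wahl, \emph{Vanishing theorems for resolutions of surface singularities}, Invent. Math. \textbf{31} (1975).

\end{thebibliography}

\end{document}
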